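\documentclass[10pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}[subsubsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\pg}[1]{\par\medskip\refstepcounter{subsubsection}\noindent\textbf{\thesubsubsection. #1.} --- }
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\PW}{PW}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\F}{\mathcal F}
\newcommand{\Sc}{\mathcal S}
\newcommand{\sF}{\mathsf F}
\newcommand{\h}{\mathfrak h}
\newcommand{\ug}{\mathfrak u}
\newcommand{\tu}{\widetilde{\mathfrak u}}
\newcommand{\eps}{\varepsilon}

\title{A Paley--Wiener theorem for Jacquet--Rallis\\ orbital integrals}
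\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We describe the space of infinitesimal Jacquet--Rallis orbital integrals over a $p$-adic field, in every rank $n$. A square-integrable function on the categorical quotient is an orbital integral if and only if $3n+3$ explicit transforms of it have bounded support, and the size of these supports controls the level of a test function. The criterion involves only a two-dimensional representation of the Weil group. We deduce that the Jacquet--Rallis transfer preserves the level: exactly if $p$ is odd and $p>n$, and up to a constant in general. We also obtain a smooth transfer between unitary groups attached to two different quadratic extensions.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Main results}

\pg{The Jacquet--Rallis comparison}
The Gan--Gross--Prasad conjecture for $U(n)\times U(n+1)$ was proved by comparing two relative trace formulas introduced by Jacquet and Rallis (cf.\ \cite{JR,Z1,BPCZ}). Chaudouard and Zydor \cite{CZ} showed that every geometric term of these formulas, however singular, depends only on the regular semisimple orbital integrals of the test function, and that the terms agree when these integrals agree. At each place, the comparison therefore takes place inside one space of functions on the categorical quotient: the space of orbital integrals.

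Which functions belong to this space? In rank one the answer is classical (cf.\ §\ref{S:example}). In rank two there are germ expansions \cite{Z2,RSZ}. As soon as $n\geq2$ there are infinitely many nilpotent orbits, and it is pointed out in \cite[§1.2]{CZ} that the rank one method seems hard to extend. Zhang \cite{Z1} proved that the linear and the unitary spaces coincide at the finite places, but his argument does not describe them and gives no bound for the level of a transfer. In this article we answer the question, in the infinitesimal setting, for all $n$ and all $p$-adic fields.

\pg{Orbital integrals}\label{S:orb}
Let $F$ be a finite extension of $\mathbb Q_p$ and let $n\geq 1$. A \emph{datum} is a pair $(E,\mu)$, where $E$ is a quadratic étale $F$-algebra and $\mu$ is a unitary character of $E^\times$. It defines a two-dimensional representation
$$\sigma=\Ind_{E/F}\mu$$
of the Weil group of $F$. If $E=F\times F$, this is the sum of the two components of $\mu$.

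Let $V$ be a non-degenerate Hermitian $E$-module of rank $n$. Let $U$ be its unitary group and $\h$ the space of self-adjoint endomorphisms. The group $U$ acts on $\tu=\h\oplus V$. For $w=(X,v)\in\tu$ put
$$P=\det(t-X)=t^n+P_1t^{n-1}+\dots+P_n,\qquad m_i=\langle X^iv,v\rangle,\qquad \delta(w)=v\wedge Xv\wedge\dots\wedge X^{n-1}v.$$
The invariant of $w$ is $a(w)=(P_1,\dots,P_n,m_0,\dots,m_{n-1})\in\A=F^{2n}$. We fix a generator of $\wedge^nV$ and view $\delta(w)$ in $E$. We call $w$ \emph{regular} if $\delta(w)\in E^\times$. For $f\in C_c^\infty(\tu)$ and $a\in\A$, set
$$O(f)(a)=\int_U f(gw)\,\mu(\delta(gw))\,dg$$
if there is a regular $w\in\tu$ with $a(w)=a$, and $O(f)(a)=0$ otherwise. Let $\Sc=\bigoplus_VC_c^\infty(\tu)$, the sum being over the isometry classes of $V$. There are two classes if $E$ is a field and one if $E$ is split. We extend $O$ linearly to $\Sc$. Its values lie in $L^2(\A)$, and they span a dense subspace (Proposition \ref{prop:L2}).

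Let $E$ be a field and $\eta$ its quadratic character. The datum $(E,1)$ gives the unitary orbital integrals of Jacquet and Rallis. The datum $(F\times F,(\eta,1))$ gives their linear orbital integrals, transfer factor included. In both cases $\sigma=1\oplus\eta$.

\pg{Two transforms on the quotient}\label{S:transforms}
Let $\psi$ be a non-trivial additive character of $F$. We define two unitary operators on $L^2(\A)$. They depend on $\sigma$ and $\psi$, but not otherwise on the datum.

The operator $\F_2=\F_{2,\psi}$ acts for fixed $P$, which we may assume separable. Let $K=F[t]/(P)$. The formula $m_i=\Tr_{K/F}(t^i\beta)$ identifies the fibre of $\A$ over $P$ with $K$. For $\xi\in L^2(K)$ consider the Mellin--Plancherel transform $M\xi(\chi)=\int_{K^\times}\xi(\beta)\chi(\beta)|\beta|_K^{1/2}d^\times\beta$, where $\chi$ is a unitary character of $K^\times$. Then $\F_2$ is the Hankel transform defined by
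\begin{equation}\label{eq:F2}
M(\F_2\xi)(\chi^{-1}\omega_K^{-1})=\gamma(\tfrac12,\sigma_K\otimes\chi,\psi_K)\,M\xi(\chi).
\end{equation}
Here $\sigma_K$ is the restriction of $\sigma$, $\omega_K=\det\sigma_K$ and $\psi_K=\psi\circ\Tr_{K/F}$. The gamma factor is a product over the field factors of $K$, and it has modulus one.

The operator $\F_1$ is defined by induction on $n$. In rank $0$ both operators are the identity. Let $Q$ be the polynomial part of $P\sum_{i<n}m_it^{-i-1}$. On the open set where $\tau=m_0$ is non-zero, one step of Euclid's algorithm,
\begin{equation}\label{eq:euclid}
Q=\tau P^\flat,\qquad P=(t-d)P^\flat-\tau^{-1}Q^\flat,
\end{equation}
gives coordinates $(\tau,d,a^\flat)\in F^\times\times F\times\A^\flat$. The sign $\flat$ marks objects of rank $n-1$. The operator $\F_1$ acts for fixed $\tau$, by
\begin{equation}\label{eq:F1}
\F_1=\sF_{d^2/2}\otimes\big(\F_1^\flat\circ\F^\flat_{2,\psi(\cdot/\tau)}\big),
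\end{equation}
where $\sF_{d^2/2}$ is the usual Fourier transform in $d$, normalized as in §\ref{S:weil}.

Except in Section \ref{sec:fourier}, we take $\psi$ trivial on the maximal ideal and non-trivial on the ring of integers $\mathcal O$. The functions $q_1=\frac12\tr X^2$ and $q_2=\langle v,v\rangle$ descend to $\A$. Let $\Sigma$ be the family of the $3n+3$ operators $\gamma_1\gamma_2$ with
$$\gamma_1\in\{1\}\cup\{\F_1\circ\psi(jq_1):0\leq j<n\},\qquad\gamma_2\in\{1,\ \F_2,\ \F_2\circ\psi(q_2)\}.$$
For $R>0$, let $\A(R)\subset\A$ be the box $|P_i|\leq R^i$, $|m_i|\leq R^{i+2}$. The \emph{Paley--Wiener space} is
$$\PW_R(\sigma)=\{\Phi\in L^2(\A):\ \gamma\Phi\text{ is supported in }\A(R)\text{ for all }\gamma\in\Sigma\}.$$

\pg{Level of a test function}\label{S:level}
Every self-dual norm $x$ on $V$ defines a norm $\|\cdot\|_x$ on $\tu$ (cf.\ §\ref{S:norms}). Let $\Sc_R\subset\Sc$ be the span of the functions $f$ such that, for some $x$, both $f$ and its Fourier transform are supported in the ball $\|w\|_x\leq R$. We say that the elements of $\Sc_R$ have \emph{level at most $R$}. Every test function has finite level. For odd $p$ and $R\geq1$, the space $\Sc_R$ is spanned by the functions on the Moy--Prasad type quotients $\{\|w\|_x\leq R\}/\{\|w\|_x<R^{-1}\}$. In particular $\Sc_1$ is the space of functions of depth zero.

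Let $R_\mu\geq|2|^{-1}$ be the least number such that $\mu(u)=1$ for all $u\in E^\times$ of norm $1$ with $|u-1|<R_\mu^{-2}$. If $p$ is odd and $\mu$ is tame, then $R_\mu=1$.

\pg{The main result}
There is an integer $k\geq0$, depending only on $n$, such that the three theorems below hold with
$$\kappa=|2\cdot n!|^{-k}.$$
Note that $\kappa=1$ if $p$ is odd and $p>n$.

\begin{theorem}\label{thm:main} (cf.\ §\ref{S:proofmain})
For every datum $(E,\mu)$ and every $R\geq R_\mu$,
$$O(\Sc_R)\subset\PW_R(\sigma)\subset O(\Sc_{\kappa R}).$$
In particular, a function $\Phi\in L^2(\A)$ is an orbital integral if and only if the functions $\gamma\Phi$, $\gamma\in\Sigma$, have bounded support. If $p$ is odd and $p>n$, then $O(\Sc_R)=\PW_R(\sigma)$.
\end{theorem}

The space in the middle no longer refers to a group. This gives a transfer theorem.

\begin{theorem}\label{thm:transfer} (cf.\ §\ref{S:prooftransfer})
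Let $(E,\mu)$ and $(E',\mu')$ be data with $\Ind\mu\simeq\Ind\mu'$, and let $R\geq\max(R_\mu,R_{\mu'})$. For every $f\in\Sc_R$ there is $f'\in\Sc'_{\kappa R}$ with $O(f)=O'(f')$. Two cases are the following.
\begin{enumerate}
\item The Jacquet--Rallis transfer multiplies the level by at most $\kappa$, in both directions. If $p$ is odd and $p>n$, it preserves every level $R\geq1$, and in particular depth zero. The extension may be ramified.
\item Let $E\neq E'$ be quadratic fields over $F$, and let $\eta'$ be the quadratic character of $E'$. There is a unitary character $\mu$ of $E^\times$ with $\mu(y/\bar y)=\eta'(y\bar y)$. For each such $\mu$ there is $\mu'$ with $\Ind\mu\simeq\Ind\mu'$. Hence there is a smooth transfer between the unitary groups of $E/F$ and those of $E'/F$.
\end{enumerate}
\end{theorem}

\pg{Further results}
We also prove a finiteness theorem of Howe type. The operators of $\Sigma$ lift to automorphisms of $\Sc$, made of partial Fourier transforms (cf.\ §\ref{S:lift}). A \emph{distribution} is a linear form $D$ on $C_c^\infty(\tu)$. We call it \emph{equivariant} if $D(f\circ g)=\mu(\det g)^{-1}D(f)$ for all $g\in U$.

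\begin{theorem}\label{thm:finite} (cf.\ §\ref{S:proofmain})
Let $R\geq R_\mu$. The equivariant distributions $D$ such that $D\circ\gamma^{-1}$ is supported in $a^{-1}(\A(R))$ for all $\gamma\in\Sigma$ form a finite-dimensional space. The space $\PW_R(\sigma)$ is finite-dimensional.
\end{theorem}

Thus the orbital integrals of all functions of a given level are combinations of finitely many fixed functions on $\A$, which depend only on $\sigma$. This replaces the missing finite germ expansion.

\pg{Earlier work and scope}
The existence of the Jacquet--Rallis transfer over $p$-adic fields is Zhang's theorem \cite[Theorem 2.6]{Z1}. In case 1 of Theorem \ref{thm:transfer}, what is new is the control of the level. Our proof uses neither Luna slices nor Aizenbud's uncertainty principle \cite{Aiz}. Explicit transfers are known for particular functions, notably the unit \cite{Yun,BP} and functions attached to vertex lattices \cite{ZZ}. For endoscopy in depth zero, see \cite{KV}. A Paley--Wiener theorem on the spectral side, for $GL_n(F)\backslash GL_n(E)$, is the subject of \cite{Cou}.

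The results of this article are local and infinitesimal. They prove no new case of the Gan--Gross--Prasad conjecture. They say nothing about the archimedean places (for which see \cite{Xue}), and we do not construct global singular terms for the data of case 2.

\subsection{Strategy and plan of the article}

\pg{The rank one case}\label{S:example}
Take $n=1$ and the linear datum, and discard the factor $\h=F$. The orbital integrals are the functions
$$m\mapsto\int_{F^\times}f(b,m/b)\eta(b)\,d^\times b.$$
They are locally constant on $F^\times$, have bounded support, and equal $c_1+c_2\eta(m)$ near $0$. Up to the factor $|m|^{1/2}$, they form the Kirillov model of the representation of $GL_2(F)$ with parameter $1\oplus\eta$, and $\F_2$ is the action of the Weyl element. A vector $\Phi$ of the Hilbert completion is smooth under $SL_2(F)$ if and only if it is fixed by small upper and lower unipotent matrices. This means that $\Phi$ and $\F_2\Phi$ have bounded support. So Theorem \ref{thm:main} generalizes the description of the Kirillov model as a space of smooth vectors. In higher rank we have no compact group to average over, and we argue differently.

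\pg{Strategy}
We first show that $\F_1$ and $\F_2$ are induced by the partial Fourier transforms of $\tu$. For the Jacquet--Rallis data, the compatibility of transfer with these transforms is due to Zhang \cite[Theorem 4.17]{Z1}. We follow his induction on the rank, in the light of Beuzart-Plessis \cite{BP}.

We then work in the phase space $\tu\times\tu$. We show that $\Sc_R$ has an invariant orthogonal complement. It is spanned by functions concentrated on cells that are large for every norm. The argument is that of Moy and Prasad \cite{MP} for minimal $K$-types, moved from the group to the phase space. Related ideas occur in \cite{Howe,DeB,Pan}.

Suppose that a distribution as in Theorem \ref{thm:finite} does not vanish on such a cell. Equivariance forces the moment map to be small on the cell. The support conditions force $3n+3$ families of invariants to be small. The moment map equation is the ADHM equation, and reordering words as in \cite[Chapter 2]{Nak} shows that the cell is almost nilpotent. It is then smaller for another norm, which is a contradiction. Finally, the orbital integrals of $\Sc_R$ form a finite-dimensional space, so orthogonal projection onto it finishes the proof.

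\pg{Plan}
Section \ref{sec:notation} fixes notation. Section \ref{sec:fourier} treats the Fourier transforms. Section \ref{sec:level} constructs the complement of $\Sc_R$. Section \ref{sec:nilp} contains the nilpotency criterion. The theorems are proved in Section \ref{sec:proofs}.

\section{General notation}\label{sec:notation}

\subsection{Hermitian spaces and Fourier transforms}

\pg{Linear notation}\label{S:linear}
Let $|\cdot|$ be the normalized absolute value of $F$. We extend it to field extensions, and by the maximum to $F\times F$. The module of an étale algebra $K$ is written $|\cdot|_K$. Hermitian forms are linear in the first variable.

If $E$ is a field, put $(E_0,V_0)=(E,V)$, and attach to $w=(X,v)$ the triple $(X,b,c)$ with $b=v$ and $c=\langle\cdot,v\rangle$. If $E$ is split, put $E_0=F$ and write $V=V_0\oplus V_0^*$. Then $U=GL(V_0)$, $\h=\End(V_0)$ and $v=(b,c)$. In both cases $w$ is a triple
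$$(X,b,c)\in\End_{E_0}(V_0)\oplus V_0\oplus V_0^*,\qquad m_i=cX^ib.$$
Let $\ug\subset\End_{E_0}(V_0)$ be the Lie algebra of $U$. It acts by $Z\cdot(X,v)=([Z,X],Zv)$.

\pg{Regular elements}\label{S:regular}
Define $m_i$ for $i\geq n$ by the Cayley--Hamilton relation, and put $\Delta=\det(m_{i+j})_{0\leq i,j<n}$. Up to sign this is the resultant of $P$ and $Q$, so it is an absolutely irreducible polynomial on $\A$. Since $\Delta$ is the Gram determinant of $v,\dots,X^{n-1}v$, the element $w$ is regular if and only if $\Delta(a(w))\neq0$.

Let $a\in\A$ with $\Delta(a)\neq0$. Up to a unique isomorphism there is exactly one triple $(V,X,v)$ with invariant $a$. It is the module $E[t]/(P)$ with the form $\langle t^i,t^j\rangle=m_{i+j}$, the operator $t$ and the vector $1$. So $a$ is attained for exactly one class of $V$, and its fibre is a single closed orbit with trivial stabilizer.

\pg{Weil transforms}\label{S:weil}
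Let $(N,q)$ be a non-degenerate quadratic space, with polar form $B(y,y')=q(y+y')-q(y)-q(y')$. Put
$$\sF_{q,\psi}f(y)=\gamma(q,\psi)\int_Nf(y')\psi(B(y,y'))\,dy',$$
where the measure is self-dual and $\gamma(q,\psi)$ is the Weil index \cite{Weil}. This operator commutes with isometries. It is a tensor product for orthogonal sums, and $\sF_{q/\tau,\psi}=\sF_{q,\psi(\cdot/\tau)}$.

We use the following facts, for a quadratic étale algebra $L$ over a $p$-adic field $K$, with norm $\mathrm N$ and character $\eta_{L/K}$ (cf.\ \cite[Lemma 1.2]{JL} and \cite{Tate}). For $\nu\in K^\times$ and a character $\rho$ of $L^\times$,
\begin{equation}\label{eq:lambda}
\gamma(\nu\mathrm N,\psi_K)=\eta_{L/K}(\nu)\lambda,\qquad\gamma(s,\Ind\rho,\psi_K)=\lambda\,\gamma(s,\rho,\psi_L),
\end{equation}
where $\lambda=\lambda(L/K,\psi_K)$ is the Langlands constant.

\pg{The lifted operators}\label{S:lift}
Let $\sF_1$ be the partial transform of $(\h,q_1)$ and $\sF_2=\sF_{2,\psi}$ that of $(V,q_2)$. They act on $C_c^\infty(\tu)$ and commute with $U$. Replacing $\F_i$ by $\sF_i$, we make each $\gamma\in\Sigma$ act on $\Sc$. From now on $B$ is the polar form of $q_1+q_2$, and $\hat f(w')=\int f(w)\psi(B(w,w'))\,dw$. On $\ug$ we put $B(Z,Z')=\tr(ZZ')$.

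\subsection{Norms}

\pg{The space $\B$}\label{S:norms}
A norm on $V_0$ is an ultrametric $E_0$-norm. We use the following results of Goldman and Iwahori \cite{GI}. Any two norms have a common orthogonal basis. For the distance $\sup_v\big|\log\|v\|_x-\log\|v\|_y\big|$, closed bounded sets of norms are compact. Note also that the non-zero values of a norm form a discrete subset of $\mathbb R_{>0}$.

A norm $x$ induces operator norms on $V_0^*$ and $\End(V_0)$. We put
$$\|w\|_x=\max(\|X\|_x,\|b\|_x,\|c\|_x),\qquad\|(w,w')\|_x=\max(\|w\|_x,\|w'\|_x).$$
If $E$ is a field, the dual of $x$ is the norm $\|v\|_{x^\vee}=\sup_{v'}|\langle v,v'\rangle|/\|v'\|_x$, and $\B$ is the set of norms with $x=x^\vee$. If $E$ is split, $\B$ is the set of all norms on $V_0$. These are the self-dual norms of §\ref{S:level}.

\begin{lemma}\label{lem:norms}
\begin{enumerate}
\item Any $x,y\in\B$ are joined by a continuous path $(x_s)_{0\leq s\leq1}$ in $\B$ such that $\|w\|_{x_s}\leq\|w\|_x^{1-s}\|w\|_y^s$ for all $w\in\tu$.
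\item For every norm $y$ on $V_0$ there is $y'\in\B$ with $\|w\|_{y'}\leq\|w\|_y$ for all $w\in\tu$.
\item Some compact subset of $\B$ meets every $U$-orbit.
\item Let $x\in\B$ and let $N$ be one of $\h,V,\ug$. Then $|B(y,y')|\leq\|y\|_x\|y'\|_x$ on $N$. For every non-zero $y\in N$ there is $y'\in N$ with $B(y,y')=1$ and $\|y'\|_x\leq|2|^{-1}\|y\|_x^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x,y$ be arbitrary norms, with common orthogonal basis $(e_i)$. Let $x_s$ be the norm with orthogonal basis $(e_i)$ and $\|e_i\|_{x_s}=\|e_i\|_x^{1-s}\|e_i\|_y^s$. The inequality in 1 is clear on matrix entries. The norm $x_s$ is the largest norm bounded by $\|\cdot\|_x^{1-s}\|\cdot\|_y^s$, so it does not depend on the basis. Using the dual basis, we see that the dual of this path is the path joining $x^\vee$ to $y^\vee$. This proves 1. If $E$ is a field, then $\|w\|_{y^\vee}=\|w\|_y$ for $w\in\tu$, and the midpoint of $y$ and $y^\vee$ is self-dual. This proves 2.

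For 3, it is enough to show that the unit balls of the norms in $\B$ form finitely many $U$-orbits. This is clear if $E$ is split. Otherwise such a ball $\Lambda$ satisfies $\varpi_E\Lambda^\vee\subset\Lambda\subset\Lambda^\vee$. Its Gram matrices therefore lie in a fixed compact set of non-degenerate Hermitian matrices. The $GL_n(\mathcal O_E)$-orbits of such matrices are open, and 3 follows.

The first inequality in 4 is clear, and so is the second assertion when $E$ is split. Let $E$ be a field. For $y\in\h$ or $\ug$, some multiple $Z$ of an elementary matrix in an orthogonal basis has $\tr(yZ)=1$ and $\|Z\|_x=\|y\|_x^{-1}$. Take $y'=(Z+Z^*)/2$ or $(Z-Z^*)/2$ respectively. For $y\in V$, choose $v$ with $\langle y,v\rangle=1$ and $\|v\|_x=\|y\|_x^{-1}$, and take $y'=v/2$.
\end{proof}

\section{Fourier transforms and orbital integrals}\label{sec:fourier}

In this section $\psi$ is any non-trivial additive character.

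\subsection{The inner product}

\pg{Measures}
Let $da$ be the Haar measure in the coordinates $(P_i,m_i)$. Over $\{\Delta\neq0\}$, the map $a$ is a $U$-torsor. Dividing a volume form on $\tu$ by an invariant form on $U$ gives a nowhere vanishing form on $\{\Delta\neq0\}$. It is a constant times $\Delta^j\,da$. Under $v\mapsto\lambda v$, each of $dw$, $da$ and $\Delta$ is multiplied by $\lambda^{2n}$, so $j=0$. We can therefore normalize the Haar measure of $U$ so that $dw=dg\,da$.

For fixed separable $P$, the measure $da$ induces a Haar measure on $K$. The passage from $(m_i)$ to the coefficients of $Q$ is unipotent. In \eqref{eq:euclid}, the two Jacobians are $\pm\tau^{n-1}$ and $\pm\tau^{1-n}$, so $da=d\tau\,dd\,da^\flat$. The operators in \eqref{eq:F2} and \eqref{eq:F1} vary continuously with $P$ and $\tau$. Hence they define unitary operators $\F_2$ and $\F_1$ on $L^2(\A)$.

\begin{proposition}\label{prop:L2}
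The space $O(\Sc)$ is a dense subspace of $L^2(\A)$. For $f,f'\in C_c^\infty(\tu)$,
\begin{equation}\label{eq:inner}
\langle O(f),O(f')\rangle=\int_U\langle f\circ g,f'\rangle_{L^2(\tu)}\,\mu(\det g)\,dg.
\end{equation}
The orbital integrals coming from different classes of $V$ are orthogonal.
\end{proposition}

\begin{proof}
Since $dw=dg\,da$ and $\delta(gw)=\det(g)\delta(w)$, formula \eqref{eq:inner} and square integrability follow from Fubini's theorem, provided that $\int_U\vol(L\cap g^{-1}L)\,dg<\infty$ for every lattice $L\subset\tu$. Use the Cartan decomposition relative to a maximal split torus. The double coset of a dominant element $u$ has volume $\ll\delta_0(u)$, where $\delta_0$ is the modulus character of a minimal parabolic subgroup. On it the integrand is $\ll\prod_\lambda\max(1,|\lambda(u)|)^{-1}$, where $\lambda$ runs over the weights of $\tu$ with multiplicity. The weights of $\h$ are those of $\ug$, and they contribute $\delta_0(u)^{-1}$. The weights of $V$ are stable under inversion and span the rational character space. Their contribution decays exponentially, so the integral converges.

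By §\ref{S:regular}, the space $O(\Sc)$ contains $C_c^\infty(\{\Delta\neq0\})$, and different classes of $V$ give disjoint supports in $\{\Delta\neq0\}$.
\end{proof}

\subsection{The two transforms}

\pg{Cut-off functions}\label{S:cutoff}
Let $H\subset U$ be a closed unimodular subgroup and $\Omega\subset U$ a compact set. There is $\alpha\in C_c^\infty(U)$ with $\int_H\alpha(gh)\,dh=1$ on $\Omega H$. For $\varphi$ integrable and supported in $\Omega H$, we have $\int_U\varphi=\int_U\alpha(g)\int_H\varphi(gh)\,dh\,dg$. We call $\alpha$ a cut-off for $\Omega H$.

\pg{The transform in $V$}
This case reduces to Tate's functional equation, as in \cite{JL}.

\begin{proposition}\label{prop:F2}
For $f\in\Sc$ we have $O(\sF_2f)=\F_2O(f)$.
\end{proposition}

\begin{proof}
Let $f\in C_c^\infty(\tu)$ and fix a separable $P$. Put $L=K\otimes_FE$ and $\mu_L=\mu\circ\mathrm N_{L/E}$, and write $\mathrm N=\mathrm N_{L/K}$. We have $\sigma_K=\Ind_{L/K}\mu_L$ and $\omega_K=\mu_L|_{K^\times}\cdot\eta_{L/K}$. The group $K^\times/\mathrm N(L^\times)$ is finite. Let $\xi$ and $\xi'$ be the restrictions of $O(f)$ and $O(\sF_2f)$ to one class $\nu\mathrm N(L^\times)$, extended by zero. It is enough to prove that $\xi'=\F_2\xi$.

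If the class is not attained in $\tu$, both functions vanish. Otherwise we may identify $V$ with $L$, equipped with the form $\Tr_{L/E}(\nu y\bar y')$. Let $X$ be multiplication by $t$. The element $(X,y)$ has invariant $\beta=\nu\mathrm N(y)$, and $\delta(X,y)=\mathrm N_{L/E}(y)\delta(X,1)$. The centralizer of $X$ is $T=\ker\mathrm N$, and the orbit of $X$ is closed.

The functions $f$ and $\sF_2f$ have supports with the same compact projection to $\h$. Let $\alpha$ be a cut-off for the set of $g$ such that $gXg^{-1}$ lies in this projection. Put
$$\phi(y)=\mu(\delta(X,1))\int_U\alpha(g)\mu(\det g)f(gXg^{-1},gy)\,dg.$$
Then $\phi\in C_c^\infty(L)$ and $\xi(\nu\mathrm Ny)=\int_T\phi(uy)\mu_L(uy)\,du$. Write $Z(\phi,\rho)=\int_{L^\times}\phi(y)\rho(y)|y|_L^{1/2}d^\times y$. With compatible measures,
$$M\xi(\chi)=\chi(\nu)|\nu|_K^{1/2}\,Z(\phi,\rho),\qquad\rho=\mu_L\cdot(\chi\circ\mathrm N).$$
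The function $\xi'$ is obtained in the same way from the Weil transform of $\phi$. By \eqref{eq:lambda}, this transform is
$$y\mapsto\lambda\,\eta_{L/K}(\nu)\,|\nu|_K\,\phi^\wedge(\nu\bar y),$$
where $\phi^\wedge$ is Tate's Fourier transform for $\psi_L$. Take $\nu\bar y$ as the new variable and use $\mu_L(y\bar y)=\omega_K(\mathrm Ny)$. We obtain
$$M\xi'(\chi^{-1}\omega_K^{-1})=\lambda\,\chi(\nu)|\nu|_K^{1/2}\,Z(\phi^\wedge,\rho^{-1}).$$
Tate's functional equation reads $Z(\phi^\wedge,\rho^{-1})=\gamma(\frac12,\rho,\psi_L)Z(\phi,\rho)$. Together with \eqref{eq:lambda}, it gives \eqref{eq:F2}.
\end{proof}

\pg{The transform in $\h$}
Here we descend to rank $n-1$.

\begin{proposition}\label{pr:F1}
For $f\in\Sc$ we have $O(\sF_1f)=\F_1O(f)$. Consequently $O(\gamma f)=\gamma O(f)$ for all $\gamma\in\Sigma$.
\end{proposition}

\begin{proof}
We argue by induction on $n$, the case $n=0$ being empty. Let $f\in C_c^\infty(\tu)$ and fix $\tau\neq0$. If $V$ does not represent $\tau$, both sides vanish over $\tau$. Otherwise fix $v$ with $\langle v,v\rangle=\tau$ and let $V^\flat=v^\perp$. By Witt's theorem, $\{q_2=\tau\}$ is the orbit of $v$, and its stabilizer is $U^\flat$.

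Each $X\in\h$ is given by a unique $(d,X^\flat,v^\flat)\in F\oplus\tu^\flat$, through
$$Xv=dv+v^\flat,\qquad Xy=X^\flat y+\tau^{-1}\langle y,v^\flat\rangle v\quad(y\in V^\flat).$$
The Schur complement formula shows that $a(X,v)$ has coordinates $(\tau,d,a(X^\flat,v^\flat))$ in the sense of \eqref{eq:euclid}. Moreover
\begin{equation}\label{eq:split}
\delta(X,v)=v\wedge\delta(X^\flat,v^\flat),\qquad q_1(X)=\tfrac12d^2+q_1(X^\flat)+\tau^{-1}q_2(v^\flat).
\end{equation}
The supports of $f$ and $\sF_1f$ have the same projection to $V$. Let $\alpha$ be a cut-off, relative to $U^\flat$, for the set of $g$ such that $gv$ lies in this projection. Put
$$f^\flat(d,X^\flat,v^\flat)=\int_U\alpha(g)\mu(\det g)f(gXg^{-1},gv)\,dg.$$
By the first identity in \eqref{eq:split}, we have
$$O(f)(\tau,d,a^\flat)=c_\tau\,O^\flat(f^\flat(d,\cdot))(a^\flat),$$
where the constant $c_\tau$ does not depend on $f$. By the second identity and §\ref{S:weil}, the function $(\sF_1f)^\flat$ is the image of $f^\flat$ under $\sF_{d^2/2}\otimes\sF_1^\flat\sF^\flat_{2,\psi(\cdot/\tau)}$. The induction hypothesis and Proposition \ref{prop:F2} now give \eqref{eq:F1}.
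\end{proof}

\section{The filtration by level}\label{sec:level}

In this section and the next, $V$ is fixed and we write $\Sc$ for $C_c^\infty(\tu)$.

\subsection{Cells}

\pg{Definition}\label{S:cells}
For $x\in\B$, let $L_x(r)$ and $L_x(r^-)$ be the lattices in $\tu$ defined by $\|w\|_x\leq r$ and $\|w\|_x<r$. Since the values of the norm are discrete, $L_x(r^-)=L_x(r')$ for some $r'<r$, and $L_x(r)=L_x(r''^-)$ for all $r''>r$ close to $r$.

Let $L=L_x(\rho^-)$ with $\rho>|2|^{-1}$, and let $L^\perp$ be its annihilator for $\psi\circ B$. By Lemma \ref{lem:norms}(4),
\begin{equation}\label{eq:perp}
L_x(\rho^{-1})\subset L^\perp\subset L_x(|2|^{-1}\rho^{-1})\subset2L.
\end{equation}
A \emph{cell of radius $\rho$} for $x$ is a set $\C=(w+L)\times(w'+L)$ in $\tu\times\tu$. For example, $L_x(R)^2$ is a cell if $R\geq|2|^{-1}$. Let $\Sc(\C)$ be the space of $f$ supported in $w+L$ such that $\hat f$ is supported in $w'+L$. It is finite-dimensional. The condition on $\hat f$ is equivalent to
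\begin{equation}\label{eq:eigen}
f(u+l)=\psi(-B(l,w'))f(u)\qquad(u\in\tu,\ l\in L^\perp).
\end{equation}
By definition, $\Sc_R=\sum_{x\in\B}\Sc(L_x(R)^2)$.

Let $z=(w,w')$, with $w=(X,v)$ and $w'=(X',v')$. For $\gamma=\gamma_1\gamma_2\in\Sigma$ define $z_\gamma=(X_\gamma,v_\gamma)\in\tu$ as follows. We put $X_\gamma=X$ if $\gamma_1=1$, and $X_\gamma=X'-jX$ if $\gamma_1=\sF_1\circ\psi(jq_1)$. We put $v_\gamma=v$, $v'$ or $v'-v$, in the order in which the $\gamma_2$ were listed.

\begin{lemma}\label{lem:cells}
\begin{enumerate}
\item If $\C\subset\C'$, then $\Sc(\C)\subset\Sc(\C')$. If $\C$ and $\C'$ are disjoint, then $\Sc(\C)\perp\Sc(\C')$. The two cells may belong to different norms.
\item If a cell $\C'$ for $x$ is partitioned into cells $\C$ for $x$ of a common radius, then $\Sc(\C')=\bigoplus\Sc(\C)$.
\item If $\C=z+L^2$ and $f\in\Sc(\C)$, then $\gamma f$ is supported in $z_\gamma+L$ for all $\gamma\in\Sigma$.
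\end{enumerate}
\end{lemma}

\begin{proof}
The inclusion in 1 is obvious. Cells are products, so two disjoint cells have disjoint first or disjoint second projections. Orthogonality follows, using Plancherel's formula in the second case. For 2, the inclusion $L^\perp\subset L$ shows that multiplication of $f$ by the indicator of a coset of $L$ commutes with multiplication of $\hat f$ by such an indicator. The products of these projections give the decomposition.

For 3, the space $\Sc(\C)$ is a tensor product of analogous spaces on $\h$ and on $V$, so we may treat each factor separately. Take the factor $\h$. For $u\in X+L$ and $l\in L^\perp$ we have $q_1(u+l)=q_1(u)+B(u,l)+B(l/2,l)$, and $l/2\in L$ by \eqref{eq:perp}. Hence $\psi(jq_1)f$ satisfies \eqref{eq:eigen} with $X'-jX$ in place of $X'$. Its Fourier transform is therefore supported in $X'-jX+L$. The factor $V$ is treated in the same way.
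\end{proof}

\subsection{An invariant complement}

\pg{Minimal cells}
A cell $\C$ of radius $r$ for $x$ is \emph{minimal} if it is contained in $L_x(r)^2$ and if $\|z\|_y\geq r$ for all $z\in\C$ and all $y\in\B$. Let $\Sc^R$ be the span of the spaces $\Sc(\C)$, for the minimal cells $\C$ of radius $>R$.

\begin{proposition}\label{prop:dec}
Let $R\geq|2|^{-1}$.
\begin{enumerate}
\item The space $\Sc_R$ is spanned by the $U$-translates of a finite-dimensional subspace.
\item We have $\Sc=\Sc_R\oplus\Sc^R$. The two summands are $U$-stable and orthogonal in $L^2(\tu)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $r\geq|2|^{-1}$ and $x\in\B$. Since the values of $x$ are discrete, there are $r'>r$ and a neighbourhood of $x$ on which $L_y(r')\subset L_x(r)$. Cover the compact set of Lemma \ref{lem:norms}(3) by finitely many such neighbourhoods. This proves 1. It also shows:
\begin{equation}\label{eq:open}
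\text{for every }r\geq|2|^{-1}\text{ there is }r'>r\text{ with }\Sc_{r'}=\Sc_r.
\end{equation}

Both summands in 2 are clearly $U$-stable. A minimal cell of radius $>R$ is disjoint from every $L_y(R)^2$, so they are orthogonal. Let $I$ be the set of $r\geq R$ such that $\Sc_r\subset\Sc_R+\Sc^R$. It is an interval containing $R$, and by \eqref{eq:open} it has no largest element. Since $\Sc=\bigcup_r\Sc_r$, it remains to show that $[R,r)\subset I$ implies $r\in I$, for $r>R$.

Let $x\in\B$, and partition $L_x(r)^2$ into cells $\C$ of radius $r$. If $\C$ is minimal, then $\Sc(\C)\subset\Sc^R$. Otherwise there are $z\in\C$ and $y\in\B$ with $\|z\|_y<r$. Let $(x_s)$ be the path from $x$ to $y$. For all $s>0$ we have $\|z\|_{x_s}<r$, by Lemma \ref{lem:norms}(1). For small $s$ we also have $L_x(r^-)\subset L_{x_s}(r^-)$, because $L_x(r^-)$ is a closed ball of radius $<r$. So for small $s>0$ the cell $\C=z+L_x(r^-)^2$ lies in $L_{x_s}(r')^2$, for some $r'\in[R,r)$. Hence $\Sc(\C)\subset\Sc_{r'}$. We conclude by Lemma \ref{lem:cells}(2).
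\end{proof}

\section{A nilpotency criterion}\label{sec:nilp}

\subsection{The moment map}

\pg{Paths}
Write $z=(w,w')$ with $w=(X,b,c)$ and $w'=(X',b',c')$, and put
$$J(z)=[X,X']+bc'-b'c\in\ug.$$
A direct computation gives
\begin{equation}\label{eq:moment}
B(Z\cdot w,w')=\tr(ZJ(z))\qquad(Z\in\ug).
\end{equation}
We view $z$ as a representation of a quiver with two vertices, $V_0$ and $E_0$. It has two loops $X,X'$ at $V_0$, two arrows $b,b':E_0\to V_0$, and two arrows $c,c':V_0\to E_0$. A \emph{path} is a composite of arrows.

Let $h$ run over the coordinates $P_i$ and $m_i$ of $\A$. They are homogeneous of degrees $i$ and $i+2$. The entries of $J(z)$ and the functions $h(z_\gamma)$ are polynomials with integer coefficients in the entries of the six arrows. So they make sense for arbitrary matrices over any field.

\begin{lemma}\label{lem:alg}
Consider six such matrices over a field in which $2\cdot n!\neq0$. Assume that $J(z)=0$ and that $h(z_\gamma)=0$ for all $h$ and all $\gamma\in\Sigma$. Then every path of length $2n+1$ is zero.
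\end{lemma}

\begin{proof}
Let $Z=X'-jX$ with $0\leq j<n$, and let $0\leq i<n$. The three choices of $v_\gamma$ give
$$cZ^ib=c'Z^ib'=0,\qquad c'Z^ib+cZ^ib'=0.$$
Since $[X,X']=[X,Z]$, the equation $\tr(Z^iJ(z))=0$ gives $c'Z^ib=cZ^ib'$. So $c_*Z^ib_*=0$ for all $c_*\in\{c,c'\}$ and $b_*\in\{b,b'\}$. This expression is a polynomial in $j$ of degree $<n$ with $n$ distinct roots. It therefore vanishes identically.

We claim that $c_*\pi b_*=0$ for every word $\pi$ in $X,X'$ of length $i<n$. We use induction on $i$. Exchanging two adjacent letters of $\pi$ changes $c_*\pi b_*$ by a term $\pm c_*\pi_1(bc'-b'c)\pi_2b_*$, which is zero by induction. So $c_*\pi b_*$ depends only on the number $l$ of letters $X$ in $\pi$. The coefficient of $j^l$ in $c_*(X'-jX)^ib_*$ is then $\pm\binom ilc_*\pi b_*$. Since $\binom il\neq0$ in the field, the claim follows.

Let $N$ be the span of the vectors $\pi b_*$ with $\pi$ of length $<n$. For dimension reasons it is stable under $X$ and $X'$. It contains $b,b'$ and is killed by $c,c'$. Hence $c_*\pi b_*=0$ for all words $\pi$. Moreover $X$ and $X'$ commute on $N$ and on the quotient by $N$, because $J(z)=0$. They are nilpotent, since their characteristic polynomials are among the $P(z_\gamma)$. They are thus simultaneously strictly triangular, and every word of length $n$ vanishes. Finally, a path of length $2n+1$ contains either a subpath $c_*\pi b_*$ or $n$ consecutive loops.
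\end{proof}

\subsection{The quantitative form}

\pg{The constant}\label{S:constant}
Let $\mathfrak a$ be the ideal generated, over $\mathbb Z$, by the entries of $J(z)$ and the $h(z_\gamma)$. Let $e$ be an entry of a path of length $2n+1$. By Lemma \ref{lem:alg}, the polynomial $2\cdot n!\cdot e$ lies in every prime ideal containing $\mathfrak a$. So there is an integer $k_0=k_0(n)\geq1$ such that $(2\cdot n!\cdot e)^{k_0}\in\mathfrak a$ for all such $e$. Put
$$\eps_0=|2\cdot n!|^{k_0},\qquad k=k_0+2,\qquad\kappa=|2\cdot n!|^{-k}.$$

\begin{lemma}\label{lem:quant}
Let $x\in\B$, $r>0$ and $z\in\tu\times\tu$. Assume that
$$\|z\|_x\leq r,\qquad\|J(z)\|_x<\eps_0r^2,\qquad|h(z_\gamma)|<\eps_0r^{\deg h}\quad\text{for all }h\text{ and }\gamma.$$
Then $\|z\|_y<r$ for some $y\in\B$.
\end{lemma}

\begin{proof}
Choose an orthogonal basis for $x$. Pass to a valued extension of $E_0$ whose value group contains $r$ and the norms of the basis vectors. After rescaling the basis and $z$, the entries of $z$ have absolute value $\leq1$, and the generators of $\mathfrak a$ have absolute value $<\eps_0$. Hence $|e|<1$ for all the entries $e$ above. In other words, each path of length $2n+1$ has operator norm $<r^{2n+1}$ for $x$. Choose $\rho<r$ such that all these norms are $\leq\rho^{2n+1}$.

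We now use the extremal norm of Rota and Strang \cite{RS}. On each of the two vertex spaces put
$$\|u\|'=\sup_\pi\rho^{-\ell(\pi)}\|\pi u\|,$$
where $\pi$ runs over the paths starting at that vertex, the empty path included, and $\ell(\pi)$ is the length. The supremum is finite, so these are norms. For them every arrow has operator norm $\leq\rho$. Divide both norms by the same constant, so that the one on $E_0$ becomes $|\cdot|$. We obtain a norm $y$ on $V_0$ with $\|z\|_y\leq\rho$. By Lemma \ref{lem:norms}(2) we may take $y\in\B$.
\end{proof}

\section{Proofs of the theorems}\label{sec:proofs}

\subsection{Vanishing on the complement}

\pg{The key statement}
We keep the constants of §\ref{S:constant}.

\begin{proposition}\label{prop:key}
Let $R\geq R_\mu$. Let $D$ be an equivariant distribution on $\tu$ such that $D\circ\gamma^{-1}$ is supported in $a^{-1}(\A(R))$ for all $\gamma\in\Sigma$. Then $D$ vanishes on $\Sc^{\kappa R}$.
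\end{proposition}

\begin{proof}
Suppose that $D$ is non-zero on $\Sc(\C)$, where $\C$ is a minimal cell of radius $r>\kappa R$ for $x$. Put $\rho=r/\kappa$, so that $r\geq\rho>R\geq|2|^{-1}$. Put $L=L_x(\rho^-)$. By Lemma \ref{lem:cells}(2) there are $z=(w,w')\in\C$ and $f\in\Sc(z+L^2)$ with $D(f)\neq0$. We have $\|z\|_x=r$. We check the other two hypotheses of Lemma \ref{lem:quant}.

\emph{The invariants.} Let $\gamma\in\Sigma$. Since $(D\circ\gamma^{-1})(\gamma f)\neq0$, the support of $\gamma f$ contains a point $u$ with $a(u)\in\A(R)$. By Lemma \ref{lem:cells}(3), $\|u-z_\gamma\|_x<\rho$. Let $h$ be a coordinate of degree $i$. Then $|h(u)|\leq R^i<\rho r^{i-1}$ and $|h(u)-h(z_\gamma)|<\rho r^{i-1}$. So
$$|h(z_\gamma)|<\kappa^{-1}r^i\leq\eps_0r^i.$$

\emph{The moment map.} Put $\theta=(\rho r)^{-1}$, so that $\theta<R^{-2}\leq1$. Let $Z\in\ug$ with $\|Z\|_x\leq\theta$, and let $g=(1+Z)(1-Z)^{-1}\in U$. Then $g$ preserves $x$ and $|\det g-1|<R_\mu^{-2}$. Hence $D(f\circ g)=D(f)$.

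Let $u\in w+L$. We have $\|gu-u\|_x\leq\theta r=\rho^{-1}$, so $gu-u\in L^\perp\subset L$ by \eqref{eq:perp}. In particular $g$ preserves $w+L$, and \eqref{eq:eigen} gives
$$f(gu)=\psi(-B(gu-u,w'))f(u).$$
Next,
$$\|gu-u-2Z\cdot u\|_x\,\|w'\|_x\leq\theta^2r^2<1,\qquad\|2Z\cdot(u-w)\|_x\,\|w'\|_x<\theta\rho r=1.$$
So we may replace $gu-u$ by $2Z\cdot w$ inside $\psi$. By \eqref{eq:moment},
$$f\circ g=\psi(-2\tr(ZJ(z)))\,f.$$
Since $D(f)\neq0$, it follows that $\psi(2\tr(ZJ(z)))=1$ whenever $\|Z\|_x\leq\theta$. The character $\psi$ is non-trivial on $\mathcal O$, so Lemma \ref{lem:norms}(4) gives $\|2J(z)\|_x<|2|^{-1}\theta^{-1}$. Thus
$$\|J(z)\|_x<|4|^{-1}\kappa^{-1}r^2\leq\eps_0r^2.$$

Lemma \ref{lem:quant} now provides $y\in\B$ with $\|z\|_y<r$. This contradicts the minimality of $\C$.
\end{proof}

\subsection{End of the proofs}

\pg{Proof of Theorems \ref{thm:main} and \ref{thm:finite}}\label{S:proofmain}
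We again let $\Sc$, $\Sc_R$ and $\Sc^R$ be direct sums over the classes of $V$.

Let $f\in\Sc(L_x(R)^2)$. By Lemma \ref{lem:cells}(3) with $z=0$, each $\gamma f$ is supported in $L_x(R)$, and $a$ maps $L_x(R)$ into $\A(R)$. By Proposition \ref{pr:F1}, $O(f)\in\PW_R(\sigma)$. This is the first inclusion.

Put $R'=\kappa R$. We have $O(f\circ g)=\mu(\det g)^{-1}O(f)$. So Proposition \ref{prop:dec}(1) shows that $O(\Sc_{R'})$ is finite-dimensional, hence closed in $L^2(\A)$. The spaces $\Sc_{R'}$ and $\Sc^{R'}$ are $U$-stable and orthogonal. By \eqref{eq:inner}, the spaces $O(\Sc_{R'})$ and $O(\Sc^{R'})$ are orthogonal. Their sum $O(\Sc)$ is dense. Therefore
\begin{equation}\label{eq:final}
O(\Sc_{R'})=O(\Sc^{R'})^\perp\quad\text{in }L^2(\A).
\end{equation}

Now let $\Phi\in\PW_R(\sigma)$. For each $V$, the distribution $D(f)=\langle O(f),\Phi\rangle$ is equivariant. For $\gamma\in\Sigma$, Proposition \ref{pr:F1} and the unitarity of $\gamma$ give $D(\gamma^{-1}f)=\langle O(f),\gamma\Phi\rangle$. So $D\circ\gamma^{-1}$ is supported in $a^{-1}(\A(R))$. By Proposition \ref{prop:key}, $\Phi$ is orthogonal to $O(\Sc^{R'})$. By \eqref{eq:final}, $\Phi\in O(\Sc_{R'})$. This proves the second inclusion. The remaining assertions of Theorem \ref{thm:main} follow, since $\Sc=\bigcup_R\Sc_R$ and the boxes $\A(R)$ exhaust $\A$.

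The second inclusion shows that $\PW_R(\sigma)$ is finite-dimensional. A distribution as in Theorem \ref{thm:finite} vanishes on $\Sc^{R'}$, by Proposition \ref{prop:key}. By Proposition \ref{prop:dec}, it is determined by its restriction to a fixed finite-dimensional subspace of $\Sc_{R'}$. This proves Theorem \ref{thm:finite}.\qed

\pg{Proof of Theorem \ref{thm:transfer}}\label{S:prooftransfer}
The space $\PW_R(\sigma)$ is the same for the two data. So Theorem \ref{thm:main} gives
$$O(\Sc_R)\subset\PW_R(\sigma)\subset O'(\Sc'_{\kappa R}).$$
Orbital integrals are locally constant on $\{\Delta\neq0\}$, so equality in $L^2(\A)$ is equality at every regular point.

Case 1 concerns the two data of §\ref{S:orb}. For odd $p$ both characters are tame, so $R_\mu=R_{\mu'}=1$.

In case 2, the formula $y/\bar y\mapsto\eta'(y\bar y)$ defines a character of the norm one group, by Hilbert's Theorem 90. Let $\mu$ be a unitary extension of it to $E^\times$. The Galois conjugate of $\mu$ is $\mu\cdot(\eta'\circ\mathrm N_{E/F})$, which differs from $\mu$ because $E\neq E'$. So $\sigma=\Ind\mu$ is irreducible, and $\sigma\otimes\eta'\simeq\sigma$. By Clifford theory, $\sigma$ is induced from a character $\mu'$ of $E'^\times$. This character is unitary because $\sigma$ is bounded.\qed

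\end{document}
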